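\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\E{\mathbf E}\def\P{\mathbf P}\def\D{\mathcal D}
\def\dist{\operatorname{dist}}\def\size{\operatorname{size}}

\begin{document}
\title{Carleson's theorem for almost every ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $f\in L^2(\T^d)$, $d\ge2$, the Fourier partial sums of $f$ over the dilates of almost every ellipsoid converge to $f$ almost everywhere. The same holds for Fourier integrals. No regularity of $f$ is assumed. The result follows from a weak type $(2,2)$ bound for the maximal ellipsoid multiplier, averaged over the ellipsoid.
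\end{abstract}
\maketitle

\section{Introduction}

To a domain $D\subset\R^d$ one associates the Fourier restriction operator
\[S_Df(x)=\int_D\widehat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi .\]
When $d=2$, the values of $S_D(f\otimes g)$ on the diagonal give the bilinear Fourier restriction $T_D(f,g)$. Grafakos and Li \cite{GL} bounded $T_D$ for the disc in the locally $L^2$ range, and Demeter and Gautam \cite{DG} went beyond that range for the lacunary polygon; see also \cite{ST,UW}. The linear theory is more rigid, since the ball multiplier is bounded on $L^p$ only for $p=2$ \cite{Fball}. On $L^2$ a basic question remains: do the restrictions to the dilates of a ball converge almost everywhere? This is Luzin's problem in dimension $d\ge2$.

For $d=1$ the answer is the Carleson--Hunt theorem \cite{C,H}, which Fefferman \cite{Fpoly} extended to polygons. For balls, convergence is known off the support of the function \cite{CS,A} and after Bochner--Riesz smoothing \cite{CRV,LW}. For general functions, the published results known to us require extra regularity, such as $\int|\widehat f|^2\log^2(2+|\xi|)\,d\xi<\infty$, the condition supplied by the Rademacher--Menshov theorem \cite{CS,CMP,CDY}.

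We show that no regularity is needed once the ball is replaced by a typical ellipsoid. On the torus, this says that the eigenfunction expansion of a given $L^2$ function converges almost everywhere for almost every flat metric. The exceptional set of ellipsoids depends on the function. We therefore do not settle Luzin's problem for the round ball, or for any other fixed ellipsoid.

Averaging over the ellipsoid helps in two ways. First, two frequencies at distance $r$ lie in a common ellipsoidal shell of thickness $\varepsilon$ with probability $O(\varepsilon/r)$. This lets us replace the ellipsoid, along each tree, by one tangent half-space. Second, the tubes attached to a given frequency point in a random direction, so averages over tubes can be controlled by averages over cubes. This lets us select trees independently of the ellipsoid, using tiles much larger than the uncertainty principle requires. Such tiles satisfy a global Bessel inequality, which plays the part of the one in \cite{DG}.

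The selection of trees by size is adapted from Lacey and Thiele \cite{LT}. The averaging is in the tradition of Marstrand's projection theorem \cite{M}; generic flat tori were used for Strichartz estimates in \cite{DGG}. Two deep results are quoted: the Carleson--Hunt theorem, and a weighted inequality that Carbery, Iliopoulou and Wang \cite{CIW} deduced from refined decoupling \cite{GIOW}.

\section{The main theorems}

Let $d\ge2$ and $e(t)=e^{2\pi it}$. The positive definite symmetric $d\times d$ matrices $Q$ carry Lebesgue measure $dQ$, and we write $Q(\xi)=\xi\cdot Q\xi$. For $f$ in $L^2(\R^d)$ or $L^2(\T^d)$ respectively, put
\[S_{Q,N}f(x)=\int_{Q(\xi)<N}\widehat f(\xi)e(x\cdot\xi)\,d\xi,\qquad
S_{Q,N}f(x)=\sum_{Q(n)<N}\widehat f(n)e(x\cdot n),\]
and let $S_Q^*f=\sup_{N>0}|S_{Q,N}f|$.

\begin{theorem}\label{conv}
Let $f$ belong to $L^2(\R^d)$ or $L^2(\T^d)$. For almost every $Q$,
\[\lim_{N\to\infty}S_{Q,N}f(x)=f(x)\quad\text{for almost every }x.\]
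\end{theorem}

On $\R^d$ this says that the spherical Fourier integrals of $f\circ A$ converge almost everywhere for almost every $A\in GL_d(\R)$. It also has a bilinear consequence: if $f,g\in L^2(\R)$, then for almost every $(Q,y)$ the restrictions $T_{\{Q<N\}}(f,g(\cdot+y))$ converge almost everywhere to $f\,g(\cdot+y)$.

The quantitative form of the result is the following. Applied to functions on $\T^d$ that depend on one coordinate, it contains Carleson's theorem.

\begin{theorem}\label{max}
Let $\mathcal Q$ be a compact set of positive definite matrices. For $f$ in $L^2(\R^d)$ or $L^2(\T^d)$ and $\lambda>0$,
\[\int_{\mathcal Q}\big|\{x:S_Q^*f(x)>\lambda\}\big|\,dQ\le C_{\mathcal Q}\,\lambda^{-2}\|f\|_2^2 .\]
\end{theorem}

Both theorems will follow from a model sum estimate. Fix an even $\eta\in C_c^\infty([-2,2])$ equal to $1$ on $[-1,1]$, and smooth the cutoff $1_{(-\infty,0)}$ by setting
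\begin{equation}\label{step}
\Phi_k(\lambda)=\int 1_{\{\lambda<4^{-k}u\}}\,\widehat\eta(u)\,du .
\end{equation}
Then $\Phi_k(\lambda)-\Phi_{k-1}(\lambda)=\mu(4^k\lambda)$, where $\mu(\lambda)=\int e(t\lambda)\psi(t)\,dt$ for some $\psi\in C_c^\infty([-2,2])$. Let $D_k^N$ be the Fourier multiplier operator with symbol $\mu(4^k(Q(\xi)-N))$. Its dependence on $Q$ is suppressed.

\begin{theorem}\label{model}
There are $k_*$ and $C$, depending only on $d$ and $\mathcal Q$, with the following property. Suppose that $f\in L^2(\R^d)$ has Fourier support in a cube $\Delta_0$ of side $1/4$ whose center has maximum norm in $[1/2,2]$. Then for all $n\ge k_*$,
\[\int_{\mathcal Q}\Big|\Big\{x:\sup_N\Big|\sum_{k=k_*}^nD_k^Nf(x)\Big|>C\Big\}\Big|\,dQ\le C\|f\|_2^2 .\]
\end{theorem}

\section{Notation}

We may assume that $\mathcal Q$ has positive measure. Probability and expectation for the uniform distribution on $\mathcal Q$ are denoted by $\P$ and $\E$. Implicit constants may depend on $d$, $\mathcal Q$ and fixed bump functions. On $\R^d$, $|\cdot|$ and $\dist$ refer to the maximum norm. The symbol $\lambda B$ denotes the concentric dilate of a cube $B$, and $\ell(B)$ is its side.

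Until the end of Section \ref{sec:model}, $f$ is as in Theorem \ref{model}, and $\Delta=2\Delta_0$. Thus $|\xi+\xi'|\ge1/2$ for $\xi,\xi'\in\Delta$. Fix an integer $V\ge1$ such that, for $Q\in\mathcal Q$ and $\xi,\xi'\in\Delta$,
\[V^{-1}\le|2Q\xi|\le V,\qquad |Q(\xi)-Q(\xi')|\le V|\xi-\xi'| .\]
Put $\Lambda=100V$ and $B^*=\Lambda B$. We take $k_*\ge16$ large in terms of $\mathcal Q$. All the frequency cubes used below then lie in $\Delta$.

Let $\D_k$ be the standard grid of half-open cubes of side $4^k$, and write $k(B)=k$ for $B\in\D_k$. With $\mathcal M$ the Hardy--Littlewood maximal operator, set
\[\Omega=\{\mathcal M(|f|^2)>1\},\qquad\text{so that }|\Omega|\lesssim\|f\|_2^2 .\]

The linear functional $Q\mapsto\zeta\cdot Q\zeta'$ has norm comparable to $|\zeta||\zeta'|$. Hence
\begin{equation}\label{trans}
\P(|\zeta\cdot Q\zeta'|\le\varepsilon)+\E\big(1+\varepsilon^{-1}|\zeta\cdot Q\zeta'|\big)^{-2}\lesssim\frac{\varepsilon}{|\zeta||\zeta'|}.
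\end{equation}
Note that $Q(\xi)-Q(\xi')=(\xi-\xi')\cdot Q(\xi+\xi')$. Throughout, $q=1+\frac1{2d}$.

\begin{lemma}\label{xray}
Let $\xi\in\Delta$, $v=2Q\xi$, $T>0$ and $h\ge0$. Then
\[\E\int\Big(\int h(x+tTv)(1+|t|)^{-10d}\,dt\Big)^2dx\lesssim T^{d(1-q)}\|h\|_{2/q}^2 .\]
\end{lemma}
\begin{proof}
The random vector $v$ has a bounded density supported in $V^{-1}\le|v|\le V$. After expanding the square, the left side is therefore $\lesssim\iint h(y)h(z)\kappa(y-z)\,dy\,dz$, where $\kappa(y)=T^{-1}|y|^{1-d}(1+|y|/T)^{-10d}$. The $L^{1/(2-q)}$ norm of $\kappa$ is $O(T^{d(1-q)})$. Apply Young's inequality.
\end{proof}

A \emph{symbol of order $k$} is a function $a$ with $|\partial^\alpha a|\lesssim_\alpha2^{3k|\alpha|/2}$ for all $\alpha$. A quantity attached to the scale $k$ is \emph{negligible} if it is $O_A(2^{-Ak})$ for every $A$. If $a$ has order $k$ and is supported in $\Delta$, integration by parts gives the following facts, uniformly in $Q$ and $N$.
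\begin{enumerate}
\item[(L1)] The kernel of $a(D)$ is $O_A(|y|^{-A})$ for $|y|\ge4^k/2$. The kernel of $D_k^Na(D)$ is $O_A(|y|^{-A})$ for $|y|\ge4V4^k$.
\item[(L2)] If $|Q(\xi)-N|\ge2^{-3k/2}$ on the support of $a$, then $D_k^Na(D)f$ is negligible off $\Omega$.
\end{enumerate}
For (L1), write the symbol of $D_k^N$ as an average of the functions $e(t(Q(\xi)-N))$ with $|t|\le2\cdot4^k$. For (L2), observe that every derivative of the full symbol is negligible.

\section{Tiles and trees}

We begin with the Bessel inequality.

\begin{lemma}\label{bessel}
Let $(B_i,a_i)$ be a finite family, where $B_i\in\D_{k_i}$, $k_i\ge k_*$, and $a_i$ is a symbol of order $k_i$ supported in $\Delta$. Suppose that each $B\in\D_k$ occurs $O(2^{dk})$ times. Suppose also that for each $i$ there are $O(1)$ indices $j$ with both $a_ia_j\not\equiv0$ and $4B_i^*\cap4B_j^*\ne\emptyset$. Then
\[\sum_i\int_{3B_i^*}|a_i(D)f|^2\lesssim\|f\|_2^2 .\]
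\end{lemma}
\begin{proof}
Let $A_i=1_{3B_i^*}a_i(D)$. By duality and Schur's test it suffices to show that $\sum_j\|A_iA_j^*\|\lesssim1$. The terms with $a_ia_j\equiv0$ vanish. If $4B_i^*\cap4B_j^*=\emptyset$, then $\rho_{ij}=\dist(3B_i^*,3B_j^*)$ is at least $\max(4^{k_i},4^{k_j})$, and (L1) gives $\|A_iA_j^*\|\lesssim\rho_{ij}^{-10d}$. For fixed $i$, there are $O(\rho^d)$ such $j$ with $\rho_{ij}\le\rho$. The remaining $O(1)$ terms are bounded.
\end{proof}

Fix a smooth $\phi\ge0$ supported in $\{|\xi|\le1\}$ whose integer translates sum to $1$. For $\theta\in2^{-k}\Z^d$ put $\phi_{k,\theta}(\xi)=\phi(2^k(\xi-\theta))$ and $f_{k,\theta}=\phi_{k,\theta}(D)f$. A \emph{tile} of scale $k\ge k_*$ is a pair $(B,\theta)\in\D_k\times2^{-k}\Z^d$. Its size is
\[\size(B,\theta)=\Big(\frac1{|B|}\int_{3B^*}|f_{k,\theta}|^2\Big)^{1/2}.\]

Let $\sigma\in\{1,\frac12,\frac14,\dots\}$. Only finitely many tiles have size greater than $\sigma$. Go through them in order of decreasing scale. Select a tile $(B,\theta)$ of scale $k$ unless some previously selected tile $(R,\xi)$ satisfies
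\[|\theta-\xi|\le2^{1-k}\quad\text{and}\quad4B^*\cap4R^*\ne\emptyset .\]
Lemma \ref{bessel} applies to the selected tiles. Let $\mathbf T_\sigma$ be the set of all tiles selected at the levels $\sigma'\ge\sigma$. We call them \emph{tops}. Then
\begin{equation}\label{count}
\sum_{(R,\xi)\in\mathbf T_\sigma}|R|\lesssim\sigma^{-2}\|f\|_2^2 .
\end{equation}

For a top $(R,\xi)$ and $k_*\le k\le k(R)$, let $R_k$ be the half-open cube obtained by enlarging $R$ by $100\Lambda\sum_{j=k}^{k(R)}4^j$ on each side. It is a union of cubes of $\D_k$. It is contained in $\widetilde R:=R_{k_*}$, and $|\widetilde R|\lesssim|R|$. The \emph{tree} of the top consists of the tiles $(B,\theta)$ of scale $k\le k(R)$ with $B\subset R_k$ and $|\theta-\xi|\le10\cdot2^{-k}$. To record which trees lie over a point, put
\begin{align*}
\Xi_\sigma(x,k)&=\{\xi:(R,\xi)\in\mathbf T_\sigma,\ k(R)\ge k,\ x\in R_k\},\\
\Theta_\sigma(x,k)&=\{\theta\in2^{-k}\Z^d:\dist(\theta,\Xi_\sigma(x,k))\le10\cdot2^{-k}\}.
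\end{align*}
These sets are constant for $x$ in a cube $B\in\D_k$, so we may write $B$ in place of $x$. They are empty for large $k$, and they increase as $\sigma$ decreases. The construction gives two further properties.
\begin{enumerate}
\item[(T1)] If $k<k'$ and $|x-x'|\le20\Lambda4^{k'}$, then $\Xi_\sigma(x',k')\subset\Xi_\sigma(x,k)$.
\item[(T2)] If $(B,\theta)$ has scale $k$ and size greater than $\sigma$, then $\theta$ is within $2^{1-k}$ of $\Xi_\sigma(B,k)$.
\end{enumerate}

Define
\[\chi^\sigma_{x,k}=\sum_{\theta\in\Theta_\sigma(x,k)}\phi_{k,\theta},\qquad
\Psi^\sigma_{x,k}=\chi^\sigma_{x,k}-\chi^{2\sigma}_{x,k}\quad(\sigma\le\tfrac12).\]
The symbol $\chi^\sigma_{x,k}$ equals $1$ within distance $9\cdot2^{-k}$ of $\Xi_\sigma(x,k)$ and vanishes beyond distance $11\cdot2^{-k}$. By (T2), the tiles that make up $\Psi^\sigma_{x,k}$ have size at most $2\sigma$. Finally, let
\[\Omega_\sigma=\Big\{\sum_{(R,\xi)\in\mathbf T_\sigma}1_{\widetilde R}>\sigma^{-3}\Big\}.\]
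Then $|\Omega_\sigma|\lesssim\sigma\|f\|_2^2$, and $\#\Theta_\sigma(x,k)\lesssim\sigma^{-3}$ for $x\notin\Omega_\sigma$. Nothing in this section depends on $Q$.

\section{Size estimates}

In this section $c>0$ is a sufficiently small constant depending only on $d$. We first treat one scale and then one tree. We recall the main inequality of \cite{CIW}.

\begin{proposition}\label{ciw}
Let $\Sigma\subset\R^d$ be a compact, strictly convex patch of a $C^2$ hypersurface with nonvanishing Gaussian curvature, and let $d\omega$ be its surface measure. For $\epsilon>0$, $M\ge1$ and $w\ge0$,
\[\int_{B(0,M)}|\widehat{g\,d\omega}|^2w\le C_{\Sigma,\epsilon}M^\epsilon\sup_\tau\Big(\int_\tau w^{\frac{d+1}2}\Big)^{\frac2{d+1}}\int_\Sigma|g|^2d\omega,\]
where $\tau$ ranges over all tubes of length $M$ and width $M^{1/2}$.
\end{proposition}

\begin{corollary}\label{weakmt}
Let $\Sigma$ be the unit sphere or a fixed compact piece of a fixed elliptic paraboloid. Suppose that $\widehat G$ is supported within $O(1/M)$ of $\Sigma$, and that $|F\cap I|\le\delta|I|$ for every cube $I$ of side $M^{1/2}$. Then
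\[\int_F|G|^2\lesssim_\epsilon M^\epsilon\delta^{\frac2{d+1}}\|G\|_2^2 .\]
\end{corollary}
\begin{proof}
After a finite splitting, $\Sigma$ is a graph. Foliate its neighborhood by vertical translates of the graph, and apply Proposition \ref{ciw} to each of them with $w=1_F$. The supremum is $O(\delta^{2/(d+1)}M)$. Minkowski's inequality and Cauchy--Schwarz in the translation parameter give the claim with $F$ replaced by its intersection with any ball of radius $M$. To sum over a covering by such balls, multiply $G$ by Schwartz cutoffs adapted to them, with Fourier support in $\{|\xi|\le1/M\}$.
\end{proof}

\begin{proposition}\label{single}
Let $k\ge k_*$, $T=4^k$ and $0<\sigma\le1$. Let $\Theta\subset2^{-k}\Z^d$ have $O(\sigma^{-16d})$ elements. For $\theta\in\Theta$, let $\widehat{g_\theta}$ be supported in $\{|\xi-\theta|\le2^{1-k}\}\subset\Delta$. Suppose that the numbers $z_\theta=T^{-d}\|g_\theta\|_2^2$ satisfy $z_\theta\lesssim\sigma^2$ and $\sum_\theta z_\theta\lesssim1$. Then
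\[\E\Big|\Big\{\sup_N\Big|\sum_\theta D_k^Ng_\theta\Big|>C\sigma^c\Big\}\Big|\lesssim\sigma^c\sum_\theta\|g_\theta\|_2^2 .\]
\end{proposition}
\begin{proof}
We may assume that all $z_\theta>0$. Apply a partition of unity on the unit scale to $\mu(\cdot-TN)$ and expand each piece in a Fourier series. This gives
\[\sup_N|D_k^Ng|\lesssim\sup_\alpha|\mu_\alpha(TQ(D))g|\]
for a fixed countable family $(\mu_\alpha)$. Each $\mu_\alpha$ is supported in an interval of length $2$, the family is bounded in $C^{20d}$, and $\sum_\alpha|\mu_\alpha|^2\lesssim1$.

\emph{Step 1: removing crowded shells.} Write $\theta\sim\theta'$ if $|Q(\theta)-Q(\theta')|\le6V2^{-k}$. By \eqref{trans}, this has probability $O((1+2^k|\theta-\theta'|)^{-1})$. Splitting the sum at $2^k|\theta-\theta'|=\sigma^{-2/d}$, we get
\[\E\sum_{\theta'\sim\theta}z_{\theta'}\lesssim\sigma^{2/d}.\]
Let $K=\sigma^{-16d-1}$. Call $\theta$ \emph{bad} if $\sum_{\theta'\sim\theta}z_{\theta'}>\sigma^{1/d}$, or if $\theta\sim\theta'$ for some $\theta'\in\Theta$ with $|\theta-\theta'|>K2^{-k}$. Each $\theta$ is bad with probability $O(\sigma^{1/d})$. By Plancherel,
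\[\E\sum_\alpha\Big\|\mu_\alpha(TQ(D))\sum_{\theta\text{ bad}}g_\theta\Big\|_2^2\lesssim\sigma^{1/d}\sum_\theta\|g_\theta\|_2^2,\]
so Chebyshev's inequality disposes of the bad $\theta$.

Let $G_{\alpha,\theta}=\mu_\alpha(TQ(D))g_\theta$. Let $\Theta_\alpha$ be the set of $\theta$ that are not bad and have $G_{\alpha,\theta}\ne0$, and put $G_\alpha=\sum_{\theta\in\Theta_\alpha}G_{\alpha,\theta}$. Any two elements of $\Theta_\alpha$ are related by $\sim$. Hence $\Theta_\alpha$ has diameter at most $K2^{-k}$, and $\sum_{\Theta_\alpha}z_\theta\le\sigma^{1/d}$.

\emph{Step 2: the square functions.} Let $v_\theta=2Q\theta$. Write $\mu_\alpha$ as a Fourier integral and use $Q(\theta+\zeta)=Q(\theta)+v_\theta\cdot\zeta+Q(\zeta)$. This gives $|G_{\alpha,\theta}|\lesssim H_\theta$, where
\[H_\theta(x)=\iint|g_\theta(x+tTv_\theta+2^ky)|\,(1+|t|)^{-10d}(1+|y|)^{-10d}\,dt\,dy .\]
Jensen's inequality and Lemma \ref{xray}, applied to $|g_\theta|^q$, show that
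\[\E\|H_\theta\|_{2q}^{2q}\lesssim z_\theta^{q-1}\|g_\theta\|_2^2 .\]
By H\"older's inequality,
\[\sup_\alpha\Big(\sum_{\theta\in\Theta_\alpha}H_\theta^2\Big)^q\le\sigma^{(q-1)/d}\sum_{\theta\in\Theta}z_\theta^{1-q}H_\theta^{2q}.\]
Let $c_1=1/(8d^2)$, and let $Y$ be the set where $\sum_{\Theta_\alpha}H_\theta^2>\sigma^{c_1}$ for some $\alpha$. It follows that $\E|Y|\lesssim\sigma^{c_1}\sum_\theta\|g_\theta\|_2^2$.

\emph{Step 3: the sums.} Fix $Q$ and $\alpha$, and let $F_\alpha=\{|G_\alpha|>\sigma^c\}\setminus Y$. A linear change of variables of bounded distortion places the Fourier support of $G_\alpha$ within $O(1/T)$ of a cap of the unit sphere of radius $O(K2^{-k})$.

Suppose first that $K^2\le2^k$. The cap is then within $O((K2^{-k})^4)=O(1/T)$ of its osculating paraboloid. After parabolic rescaling, Corollary \ref{weakmt} applies with $M=K^2$. Cubes of side $M^{1/2}$ correspond to parallelepipeds $\Pi$ with $d-1$ sides of length $\approx2^k$ and one side of length $\approx T/K$. The long side makes an angle $O(K2^{-k})$ with each $v_\theta$, $\theta\in\Theta_\alpha$. If instead $K^2>2^k$, we use the corollary for the sphere with $M=T\le K^4$, and all sides of $\Pi$ are $\approx2^k$.

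In both cases $\Pi$ lies in a translate of $\{tTv_\theta+2^ky:|t|,|y|\lesssim1\}$ for each $\theta\in\Theta_\alpha$. So $H_\theta$ is constant on $\Pi$ up to a bounded factor, and grows at most polynomially on the dilates of $\Pi$. Choose a Schwartz function $\varpi$ adapted to $\Pi$, with $|\varpi|\ge1$ on $\Pi$ and Fourier support in $\{|\xi|\lesssim2^{-k}\}$. The functions $\varpi G_{\alpha,\theta}$ have boundedly overlapping Fourier supports. If $x\in\Pi\setminus Y$, then
\[\int_\Pi|G_\alpha|^2\lesssim\sum_{\theta\in\Theta_\alpha}\int|\varpi|^2H_\theta^2\lesssim|\Pi|\sum_{\theta\in\Theta_\alpha}H_\theta(x)^2\le\sigma^{c_1}|\Pi| .\]
Thus $F_\alpha$ has density $O(\sigma^{c_1-2c})$ in every $\Pi$, and Corollary \ref{weakmt} gives
\[\sigma^{2c}|F_\alpha|\lesssim K^{4\epsilon}\sigma^{2(c_1-2c)/(d+1)}\|G_\alpha\|_2^2 .\]
Since $\sum_\alpha\|G_\alpha\|_2^2\lesssim\sum_\theta\|g_\theta\|_2^2$, the result follows for small $\epsilon$ and $c$.
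\end{proof}

We will use a localized form. For $B\in\D_k$ let
\[\tau(B)=\int|f(y)|^2(1+4^{-k}\dist(y,B))^{-2d}\,dy .\]
Then $\sum_{B\in\D_k}\tau(B)\lesssim\|f\|_2^2$, and $\tau(B)\lesssim|B|$ if $B\not\subset\Omega$.

\begin{corollary}\label{local}
Let $B\in\D_k$ with $k\ge k_*$ and $B\not\subset\Omega$, and let $2^{-k}\le\sigma\le1$. Let $\Theta\subset2^{-k}\Z^d$ have $O(\sigma^{-16d})$ elements, each with $\size(B,\theta)\le2\sigma$. Let $a$ be a symbol of order $k$, and put $h_\theta=a(D)f_{k,\theta}$. Then
\begin{multline*}
\E\Big|\Big\{x\in B\setminus\Omega:\sup_N\Big|\sum_{\theta\in\Theta}D_k^Nh_\theta(x)\Big|>C\sigma^c\Big\}\Big|\\
\lesssim\sigma^c\Big(\sum_{\theta\in\Theta}\int_{3B^*}|h_\theta|^2+2^{-k}\tau(B)\Big).
\end{multline*}
\end{corollary}
\begin{proof}
Discard the $\theta$ with $f_{k,\theta}=0$, so that $O(2^{dk})$ remain. Let $\rho$ be the convolution of $1_{B^*}$ with $2^{-dk}\kappa(2^{-k}\cdot)$, where $\kappa$ is a Schwartz function of integral $1$ with Fourier support in $\{|\xi|\le1\}$. Put $g_\theta=\rho h_\theta$. Since $1-\rho$ is negligible on $\frac12B^*$, (L1) shows that $D_k^N(h_\theta-g_\theta)$ is negligible on $B\setminus\Omega$. By the decay of $\rho$, (L1) and Plancherel, we have, up to negligible multiples of $\tau(B)$,
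\[\|g_\theta\|_2^2\lesssim\int_{2B^*}|h_\theta|^2\lesssim\int_{3B^*}|f_{k,\theta}|^2,\qquad
\sum_\theta\int_{3B^*}|f_{k,\theta}|^2\lesssim\int_{4B^*}|f|^2\lesssim|B| .\]
Now apply Proposition \ref{single}.
\end{proof}

We turn to trees. Fix $\xi_0\in\Delta$ and let $v=2Q\xi_0$. The flat counterpart of $D_k^N$ is
\[L_k^\nu g(x)=\int g(x+4^ktv)\,e(-4^kt\nu)\,\psi(t)\,dt,\]
whose symbol is $\mu(4^k(v\cdot\zeta-\nu))$.

Given a $1$-Lipschitz function $r\ge1$, its \emph{Whitney cubes} are the maximal $W\in\bigcup_{k\in\Z}\D_k$ with $4\ell(W)\le\inf_Wr$. They partition $\R^d$, and $3\ell(W)\le r\le21\ell(W)$ on $3W$. In particular the cubes $3W$ have bounded overlap. The next lemma is proved in the appendix.

\begin{lemma}\label{flat}
Let $g$ be bounded and supported in a finite union $Z$ of Whitney cubes, with $\int_W|g|^2\lesssim\sigma^2|W|$ for every Whitney cube $W$. Let
\[Xg(x)=\sup\Big\{\Big|\sum_{k=k_1}^{k_2}L_k^\nu g(x)\Big|:\nu\in\R,\ k_1\le k_2,\ 4^{k_1}\ge r(x)\Big\}.\]
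Then $\E\|Xg\|_{2q}^{2q}\lesssim\sigma^{2q}|Z|$.
\end{lemma}

For $\sigma=2^{-s}$ with $s\ge1$, we write from now on
\[m=8s,\qquad k_\sigma=\max(k_*,2m).\]

\begin{proposition}\label{tree}
Let $(R,\xi_0)\in\mathbf T_\sigma$. For $x\in\widetilde R\setminus(\Omega\cup\Omega_\sigma)$, let $\Gamma(x,Q)$ be the supremum of
\[\Big|\sum_{k=k_\sigma}^{k'}D_k^N\Psi^\sigma_{x,k}(D)f(x)\Big|\]
over all $k',J,N$ such that
\[k_\sigma\le k'\le J-m,\quad J\le k(R),\quad x\in R_J,\quad|N-Q(\xi_0)|\le12V2^{-J}.\]
Then $\E|\{x:\Gamma(x,Q)>C\sigma^c\}|\lesssim\sigma^{2+c}|R|$.
\end{proposition}
\begin{proof}
We may assume that $\widetilde R\not\subset\Omega$. Write $\nu=N-Q(\xi_0)$, $\zeta=\xi-\xi_0$ and $f_0(x)=e(-\xi_0\cdot x)f(x)$. Let $Z_0$ be the $4V\ell(R)$-neighborhood of $\widetilde R$. Then $\int_{Z_0}|f|^2\lesssim|R|$.

For each $k$ in the sum, put $i=\min(J-k,k)$. Then
\begin{equation}\label{index}
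m\le i\le k,\qquad|\nu|\le\varepsilon_{k,i}:=12V2^{-k-i},
\end{equation}
and each value of $i$ arises from at most two values of $k$.

The errors will be controlled by the following observation. Suppose that symbols $a^\nu(\xi)$ satisfy
\[|a^\nu|+4^{-k}|\partial_\nu a^\nu|\le b(\xi)(1+4^k|\lambda-\nu|)^{-2},\]
where either $\lambda=v\cdot\zeta$, or $\lambda=Q(\xi)-Q(\xi_0)$ and $b$ is supported in $\Delta$. Then for $\varepsilon\ge4^{-k}$,
\begin{equation}\label{slab}
\E\Big\|\sup_{|\nu|\le\varepsilon}|a^\nu(D)g|\Big\|_2^2\lesssim\int b(\xi)^2\,\frac\varepsilon{|\zeta|}\,|\widehat g(\xi)|^2\,d\xi .
\end{equation}
Indeed, $\sup_{|\nu|\le\varepsilon}|F|^2\lesssim\int_{-\varepsilon}^\varepsilon(4^k|F|^2+4^{-k}|F'|^2)\,d\nu$. By Plancherel this leads to the weight $b^2(1+|\lambda|/\varepsilon)^{-2}$, and \eqref{trans} bounds its expectation.

\emph{Step 1: passing to the tangent half-space.} Let $E^\nu_{k,\theta}$ be the result of applying to $f1_{Z_0}$ the multiplier
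\[\mu\big(4^k(Q(\xi)-N)\big)\phi_{k,\theta}(\xi)-\mu\big(4^k(v\cdot\zeta-\nu)\big)\phi_{k,\theta}(\xi_0).\]
Here $\theta$ ranges over the points for which $\phi_{k,\theta}$ is supported in $\Delta$. Put $c_k=\Psi^\sigma_{x,k}(\xi_0)$. By (L1), up to a negligible error,
\begin{equation}\label{compare}
\big|D_k^N\Psi^\sigma_{x,k}(D)f(x)-c_k\,e(\xi_0\cdot x)L_k^\nu f_0(x)\big|\lesssim\sigma^{-3/2}\Big(\sum_\theta|E^\nu_{k,\theta}(x)|^2\Big)^{1/2},
\end{equation}
since $\Psi^\sigma_{x,k}$ has $O(\sigma^{-3})$ terms.

We have $Q(\xi)-N=v\cdot\zeta-\nu+Q(\zeta)$. On the region $|\zeta|\le2^{-k}$, the multiplier therefore satisfies the hypothesis of \eqref{slab} with $b\lesssim2^k|\zeta|$. On the region $|\zeta|>2^{-k}$, each of its two terms does so with $b\lesssim1$. For a given $\xi$, only $O(1)$ values of $\theta$ contribute. Since $\sum_k\min(2^k|\zeta|,(2^k|\zeta|)^{-1})\lesssim1$, we obtain
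\begin{equation}\label{err1}
\E\sum_{k\ge\max(i,k_\sigma)}\sum_\theta\Big\|\sup_{|\nu|\le\varepsilon_{k,i}}|E^\nu_{k,\theta}|\Big\|_2^2\lesssim2^{-i}|R| .
\end{equation}

\emph{Step 2: light cubes.} Since $x\in R_J$, we have $\chi^\sigma_{x,k}(\xi_0)=1$ for $k\le J$. So $c_k=1-\chi^{2\sigma}_{x,k}(\xi_0)$. The numbers
\[d_k=2^k\dist(\xi_0,\Xi_{2\sigma}(x,k))\in[0,\infty]\]
satisfy $d_{k+1}\ge2d_k$. Moreover $c_k=0$ if $d_k\le9$, and $c_k=1$ if $d_k>11$. Hence $c_k$ vanishes before the first scale with $d_k>9$ and equals $1$ after that scale.

Call a cube $B\in\D_k$, $k\ge k_\sigma$, \emph{light} if $B\not\subset\Omega$ and $\dist(\xi_0,\Xi_{2\sigma}(B,k))>9\cdot2^{-k}$. Ancestors of light cubes are light. If $c_k\ne0$, then the cube of $\D_k$ containing $x$ is light. We may therefore assume that a light cube of scale at most $k(R)$ meets $\widetilde R$; otherwise all $c_k$ vanish and only the errors of Step 1 are present.

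Let $\mathsf A_j$ be the conditional expectation onto the dyadic cubes of side $2^j$. We claim that
\begin{equation}\label{light}
\int_{3B}|\mathsf A_{k+2s}f_0|^2\lesssim\sigma^2|B|\qquad\text{if $B\in\D_k$ is light.}
\end{equation}
Split $f=f'+f''$, where $f'$ is the sum of the $f_{k,\theta}$ with $|\theta-\xi_0|\le7\cdot2^{-k}$. By (T2), these tiles over $B$ have size at most $2\sigma$, which settles the contribution of $f'$. By (L1), on $3B$ the function $e(-\xi_0\cdot x)f''$ agrees, up to a negligible error, with $a(D)(f_01_{3B^*})$ for a bounded symbol $a$ that vanishes for $|\zeta|\le2^{-k}$. A step function $w$ at scale $2^j$ satisfies $\|w(\cdot+y)-w\|_2^2\lesssim2^{-j}|y|\,\|w\|_2^2$. Averaging over $|y|\le2^k$ shows that $\int_{|\zeta|\ge2^{-k}}|\widehat w|^2\lesssim2^{k-j}\|w\|_2^2$. By duality, $\mathsf A_{k+2s}a(D)$ has norm $O(\sigma)$ on $L^2$. Since $\int_{3B^*}|f|^2\lesssim|B|$, this proves \eqref{light}.

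\emph{Step 3: the stopped function.} Let
\[r(y)=\inf\{\ell(B)+\dist(y,B):B\text{ light}\},\]
and let $Z$ be the union of the Whitney cubes of $r$ that meet $Z_0$. On $Z_0$ we have $r\lesssim\ell(R)$. So $Z$ lies in a fixed dilate of $R$, and $\int_Z|f|^2\lesssim|R|$.

Each Whitney cube $W$ has $k(W)\ge k_\sigma-1\ge2s+3$. There is a light cube of side at most $16\ell(W)$ within distance $22\ell(W)$ of $W$. Its ancestor $B$ of scale $k(W)+3$ is light, and $W\subset3B$. Put $j(W)=k(W)+3+2s$, so that $2^{j(W)}\le\ell(W)$, and define
\[g=\sum_{W\subset Z}1_W\,\mathsf A_{j(W)}f_0 .\]
By \eqref{light}, $g$ satisfies the hypothesis of Lemma \ref{flat}.

Let $w_j$ equal $(\mathsf A_j-\mathsf A_{j+1})f_0$ on the cubes $W\subset Z$ with $j(W)>j$, and $0$ elsewhere. Then $f_0-g=\sum_jw_j$ on $Z$, and $\sum_j\|w_j\|_2^2\lesssim|R|$. If $c_k\ne0$, then $r(x)\le4^k$. The Whitney cubes that meet the support of the kernel of $L_k^\nu$ at $x$ then lie in $Z$ and have side at most $V4^k$. Hence
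\begin{equation}\label{stop}
L_k^\nu f_0(x)=L_k^\nu g(x)+L_k^\nu w^{(k)}(x),\qquad w^{(k)}=\sum_{j\le k+2s+V+3}w_j .
\end{equation}

Each $w_j$ has mean zero on the dyadic cubes of side $2^{j+1}$. Poincar\'e's inequality and duality give $\int|\widehat w_j|^2|\zeta|^{-2}\lesssim4^j\|w_j\|_2^2$, and so $\int|\widehat w_j|^2|\zeta|^{-1}\lesssim2^j\|w_j\|_2^2$. By \eqref{slab} and Young's inequality for sequences,
\begin{equation}\label{err2}
\begin{split}
\E\sum_{k\ge i}\Big\|\sup_{|\nu|\le\varepsilon_{k,i}}|L_k^\nu w^{(k)}|\Big\|_2^2
&\lesssim2^{-i}\sum_k\Big(\sum_{j\le k+2s+V+3}2^{(j-k)/2}\|w_j\|_2\Big)^2\\
&\lesssim\sigma^{-2}2^{-i}|R| .
\end{split}
\end{equation}

\emph{Step 4: conclusion.} By the description of the $c_k$ in Step 2, we have $|\sum_kc_kL_k^\nu g(x)|\le2Xg(x)$. The negligible errors sum to $O(\sigma)$, because $k\ge16s$. Combining \eqref{index}, \eqref{compare}, \eqref{err1}, \eqref{stop} and \eqref{err2}, we find
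\[\Gamma\lesssim\sigma+Xg+\sum_{i\ge m}\mathcal E_i,\qquad\text{where}\quad\E\|\mathcal E_i\|_2^2\lesssim\sigma^{-3}2^{-i}|R| .\]
Since $2^{-m}=\sigma^8$, the last sum exceeds $\sigma$ on a set of expected measure $O(\sigma^3|R|)$. By Lemma \ref{flat}, $Xg$ exceeds $\sigma^c$ on a set of expected measure $O(\sigma^{2q(1-c)}|R|)$. As $2q>2$, this suffices for small $c$.
\end{proof}

\section{Proof of Theorem \ref{model}}\label{sec:model}

We discard $\Omega$, the cubes $\widetilde R$ with $(R,\xi)\in\mathbf T_1$, and the sets $\Omega_\sigma$ with $\sigma\le1/2$. Their total measure is $O(\|f\|_2^2)$. Let $\sigma_k=2^{-\lfloor k/16\rfloor}$. At every remaining point $x$ we have $\chi^1_{x,k}=0$, and therefore
\[1=(1-\chi^{\sigma_k}_{x,k})+\sum_{\sigma_k\le\sigma\le1/2}\Psi^\sigma_{x,k}.\]
Accordingly,
\[\sum_{k=k_*}^nD_k^Nf(x)=\sum_{k=k_*}^nD_k^N(1-\chi^{\sigma_k}_{x,k})(D)f(x)+\sum_{\sigma\le1/2}A_\sigma^N(x),\]
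where
\[A^N_\sigma(x)=\sum_{k=k_\sigma}^nD_k^N\Psi^\sigma_{x,k}(D)f(x).\]

The $k$th term of the first sum involves $O(2^{dk})=O(\sigma_k^{-16d})$ tiles over each $B\in\D_k$. By (T2), they have size at most $\sigma_k$. Apply Corollary \ref{local} with $a=1$ and sum over $B$. The term is then $O(\sigma_k^c)$ for all $N$, outside a set of expected measure $O(\sigma_k^c\|f\|_2^2)$. Both bounds are summable in $k$.

It remains to prove, for $\sigma=2^{-s}$, that
\begin{equation}\label{goal}
\sup_N|A_\sigma^N|\lesssim s\sigma^c\quad\text{outside a set of expected measure }O(s\sigma^c\|f\|_2^2),
\end{equation}
since these bounds are summable in $s$.

Given $x$, $Q$ and $N$, let $J$ be the largest $k\ge k_*$ for which some $\xi_0\in\Xi_\sigma(x,k)$ satisfies $|N-Q(\xi_0)|\le12V2^{-k}$. Put $J=0$ if there is no such $k$. Then
\begin{equation}\label{far}
|Q(\xi)-N|\ge2^{-k}\quad\text{on the support of }\chi^\sigma_{x,k},\qquad k>J .
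\end{equation}
We split $A_\sigma^N(x)$ into three ranges of $k$.

\emph{The range $k>J$.} These terms are negligible by \eqref{far} and (L2). Their sum is $O(\sigma)$.

\emph{The range $k\le J-m$.} If this range is not empty, its contribution is at most the function $\Gamma$ of Proposition \ref{tree} for some top in $\mathbf T_\sigma$. By that proposition and \eqref{count}, all these functions are $O(\sigma^c)$ outside a set of expected measure $O(\sigma^c\|f\|_2^2)$.

\emph{The range $J-m<k\le J$.} There are at most $m$ terms. Since $k\ge2m$, the symbol $\chi^\sigma_{x,k+m}$ has order $k$. Since $k+m>J$, \eqref{far} and (L2) show that we may replace $\Psi^\sigma_{x,k}$ by $\Psi^\sigma_{x,k}(1-\chi^\sigma_{x,k+m})$, at a negligible cost. For $B\in\D_k$, $k_\sigma\le k\le n$, and $\theta\in\Theta_\sigma(B,k)\setminus\Theta_{2\sigma}(B,k)$, let
\[a_{B,\theta}=\phi_{k,\theta}\,(1-\chi^\sigma_{B,k+m}).\]
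Apply Corollary \ref{local} to each $B$ that contains a point not yet discarded. We find that all the modified terms are $O(\sigma^c)$, for every $k$ and $N$, outside a set of expected measure
\[O\Big(\sigma^c\sum_{B,\theta}\int_{3B^*}|a_{B,\theta}(D)f|^2+\sigma^c\|f\|_2^2\Big).\]

To bound the sum, let $B\in\D_k$ and $B'\in\D_{k'}$ with $k'>k+m$ and $4B^*\cap4B'^*\ne\emptyset$. By (T1), $\Xi_\sigma(B',k')\subset\Xi_\sigma(B,k+m)$. So $a_{B',\theta'}$ is supported within $11\cdot2^{-k'}<9\cdot2^{-k-m}$ of $\Xi_\sigma(B,k+m)$, where $a_{B,\theta}$ vanishes. Lemma \ref{bessel} therefore applies to each residue class of $k$ modulo $m+1$, and
\[\sum_{B,\theta}\int_{3B^*}|a_{B,\theta}(D)f|^2\lesssim m\|f\|_2^2 .\]
This proves \eqref{goal}, and with it Theorem \ref{model}.

\section{Proof of Theorem \ref{max}}

Let $f$ be as in Theorem \ref{model}. Since $\widehat f\in L^1$, we have $\Phi_n(Q(D)-N)f\to S_{Q,N}f$ pointwise. The symbols $\Phi_{k_*-1}(Q(\xi)-N)$ are uniformly smooth on $\Delta$. Hence
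\[S_Q^*f\le C\mathcal Mf+\liminf_{n\to\infty}\,\sup_N\Big|\sum_{k=k_*}^nD_k^Nf\Big| .\]
Theorem \ref{model}, Fatou's lemma and homogeneity give the desired estimate for such $f$. By a finite splitting and dilation, it holds whenever $\widehat f$ is supported in a shell $2^{n-1}\le|\xi|\le2^{n+1}$, $n\in\Z$.

For general $f\in L^2(\R^d)$, take a smooth Littlewood--Paley decomposition $f=\sum_nf_n$ into such shells. The boundary of an ellipsoid $\{Q(\xi)<N\}$ with $Q\in\mathcal Q$ meets $O(1)$ of the shells. Thus
\[S_Q^*f\lesssim\mathcal Mf+\sup_nS_Q^*f_n .\]
Adding the weak type estimates and using $\sum_n\|f_n\|_2^2\lesssim\|f\|_2^2$ proves the theorem on $\R^d$.

On $\T^d$, monotone convergence reduces us to a trigonometric polynomial $f$. Choose a Schwartz function $\rho$ with compact Fourier support and $|\rho|\ge1$ on $[0,1]^d$. For integers $M\ge1$ put $F_M=\rho(\cdot/M)f$, so that $\|F_M\|_{L^2(\R^d)}^2\lesssim M^d\|f\|_{L^2(\T^d)}^2$.

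Fix $Q$. Each of the finitely many partial sums of $f$ occurs for some $N$ different from all the values $Q(n)$, $n\in\Z^d$. For such $N$ and large $M$, we have $S_{Q,N}F_M=\rho(\cdot/M)S_{Q,N}f$. Therefore
\[|\{x\in\T^d:S_Q^*f>\lambda\}|\le\liminf_{M\to\infty}M^{-d}|\{x\in\R^d:S_Q^*F_M>\lambda\}| .\]
Integrate in $Q$, and apply Fatou's lemma and the Euclidean estimate.

\section{Proof of Theorem \ref{conv}}

If $g\in L^2$ has compact Fourier support, then $S_{Q,N}g=g$ for large $N$. So
\[\limsup_{N\to\infty}|S_{Q,N}f-f|\le S_Q^*(f-g)+|f-g| .\]
Such $g$ are dense in $L^2$. By Theorem \ref{max}, the left side vanishes for almost every $(Q,x)$ with $Q\in\mathcal Q$. Exhaust the positive definite matrices by compact sets and apply Fubini's theorem.

\section{Appendix: Truncated Carleson operators along lines}

We prove Lemma \ref{flat}. The sharp function argument follows \cite{RRT}, and the use of a Lipschitz function to encode a stopping time is borrowed from \cite{DS}.

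Fix $Q$ and a line $u\mapsto x_0+uv$. Let $h(u)$, $X(u)$ and $\rho(u)$ be the restrictions of $g$, $Xg$ and $r$ to this line. Then $\rho$ is $V$-Lipschitz. On the line, $L_k^\nu$ acts as the multiplier $\mu(4^k(\cdot-\nu))$. Let
\[\mathcal Ch=\sup_{\nu,\,k_1\le k_2}\Big|\sum_{k=k_1}^{k_2}L_k^\nu h\Big| .\]
The sums telescope, and by \eqref{step} each $\Phi_k$ is an average of sharp cutoffs. So the Carleson--Hunt theorem shows that $\mathcal C$ is bounded on $L^p(\R)$ for $1<p<\infty$. In particular $X\in L^{2q}(\R)$. Put
\[\beta(u)=\sup_{T\ge\rho(u)}\Big(\frac1T\int_{-T}^T|h(u+t)|^q\,dt\Big)^{1/q}.\]
We claim that the sharp maximal function satisfies $X^\#\lesssim\beta$.

Let $I$ be an interval containing $u_0$, and let $k_0$ be the least integer with $4^{k_0}\ge\rho(u_0)+V|I|$. Then $4^{k_0}\ge\rho$ on $I$. Let $Y$ be the part of the supremum defining $X$ in which $k_1\ge k_0$, and let $X'$ be the part in which $k_2<k_0$. On $I$ we have $Y\le X\le Y+X'$. Since
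\[e(-\nu u)L_k^\nu h(u)=4^{-k}\int h(y)e(-\nu y)\psi(4^{-k}(y-u))\,dy,\]
the smoothness of $\psi$ gives, for $u\in I$,
\[|Y(u)-Y(u_0)|\lesssim\sum_{k\ge k_0}4^{-k}|I|\,\beta(u_0)\lesssim\beta(u_0).\]

If $\rho(u_0)\le2V|I|$, then $4^{k_0}\lesssim|I|$, and on $I$ we have $X'\le\mathcal C(h1_{\{|y-u_0|\le3\cdot4^{k_0}\}})$. The $L^q$ bound for $\mathcal C$ then shows that the average of $X'$ over $I$ is $O(\beta(u_0))$. If $\rho(u_0)>2V|I|$, then $\rho\approx4^{k_0}$ on $I$. In that case $X'$ involves $O(1)$ scales, each of which contributes $O(\beta(u_0))$. This proves the claim. By the Fefferman--Stein inequality \cite{FS},
\[\|X\|_{2q}\lesssim\|\beta\|_{2q}.\]

For a Whitney cube $W$, define
\[\gamma_W(x)=\frac{1_{3W}(x)}{\ell(W)}\int|g1_W|^q(x+tv)\,dt,\qquad\gamma=\sum_W\gamma_W .\]
Let $T\ge r(x)$, and suppose that the segment $\{x+tv:|t|\le T\}$ meets $W$. Then $\ell(W)\lesssim T$. The line meets $3W$ in a chord of length $\approx\ell(W)$, on which $\gamma_W$ is constant. Consequently $\beta^q$ is dominated by the one-dimensional maximal function of $\gamma$ along the line. Integrating over parallel lines and using the bounded overlap of the cubes $3W$, we get
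\[\|Xg\|_{2q}^{2q}\lesssim\|\gamma\|_2^2\lesssim\sum_{W\subset Z}\|\gamma_W\|_2^2 .\]
Finally, Lemma \ref{xray} with $T=\ell(W)$ gives
\[\E\|\gamma_W\|_2^2\lesssim|W|^{1-q}\|g1_W\|_2^{2q}\lesssim\sigma^{2q}|W| .\]
Summing over $W\subset Z$ proves Lemma \ref{flat}.

\end{document}
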